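\documentclass[letterpaper,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,tikz}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Inf}{Inf}
\newcommand{\I}{\mathbb{I}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\KMS}{\mathrm{KMS}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\MIP}{\mathrm{MIP}}
\newcommand{\NEXP}{\mathrm{NEXP}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\begin{document}
\title{Nonlocal Games with General Noisy States via a\\ New Invariance Principle for Quantum Observables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 2020, Ji et al.\ proved that no algorithm can approximate the value of a nonlocal game whose players share unlimited perfect entanglement. In 2021, Qin and Yao showed that approximation becomes possible when two players instead share unlimited copies of a noisy state with maximally mixed marginals. In 2024, Dong et al.\ showed that the corresponding proof systems with constant-size answers capture $\NEXP$. These arguments depend on the cyclicity of the trace, and they do not cover amplitude damping or thermal noise.

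We remove the restrictions on the marginals and on the number of players. The only assumption is that no player shares a perfectly correlated random bit with the others, which holds for every state of full rank. Using an orthogonal decomposition of observables under a weighted inner product, we show that every game with $t$ answers per player has an $\epsilon$-optimal strategy in which each measurement reads only $\exp(\poly(\log t,1/\epsilon))$ copies, however many questions there are. Consequently, for every such state with algebraic entries, game values are computable, constant-size answers give exactly $\NEXP$, and approximate local state transformation is decidable.
\end{abstract}

\begin{IEEEkeywords}
Nonlocal games, noisy entanglement, quantum observables, invariance principle, maximal correlation, local state transformation.
\end{IEEEkeywords}

\section{Introduction}

In 1991, Babai, Fortnow, and Lund proved that classical multi-prover proof systems recognize exactly $\NEXP$~\cite{BFL}. In 2020, Ji et al.\ proved that entangled provers can verify the halting problem~\cite{JNVWY}. Thus, no computable number of EPR pairs suffices to play every game almost optimally. Since physical sources are imperfect, it is natural to ask what happens when the players share arbitrarily many copies of a fixed noisy state $\psi$.

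In 2021, Qin and Yao gave a computable bound on the number of copies when $\psi$ is bipartite, has maximally mixed marginals, and has maximal correlation below one~\cite{QY21}. In 2023, they extended it to quantum questions and answers~\cite{QY23}. In 2024, Dong et al.\ showed that proof systems with such states and constant-size answers collapse to $\NEXP$~\cite{DFN}. These results leave open the case of general marginals and the case of more than two players. To our knowledge, no bound was known even for an EPR pair affected by amplitude damping.

A closely related problem is local state transformation, which asks which states can be produced from copies of $\psi$ without communication. For classical sources, its approximate version was shown to be decidable by Ghazi, Kamath, and Sudan for binary targets~\cite{GKS}, and by De, Mossel, and Neeman in general~\cite{DMN}. Ghazi, Kamath, and Raghavendra then obtained explicit bounds by random projection~\cite{GKR}. For quantum sources, necessary conditions were found by Beigi~\cite{Beigi} and by Delgosha and Beigi~\cite{DB}.

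A marginal $\rho$ that is not maximally mixed creates two obstacles. First, the earlier proofs replace copies of low influence by classical Gaussian variables. For general $\rho$, the commutator of $n^{-1/2}\sum_iF_i$ and $n^{-1/2}\sum_iG_i$ concentrates at $\Tr\rho[F,G]$, which need not vanish, so the limit is not classical. Second, the expectation in $\rho^{\otimes n}$ is not a trace. The H\"older and Lipschitz estimates that turn an approximate measurement into a true one are then unavailable.

Our starting point is the analysis of Reed--Muller codes by Mandal and Pfister~\cite{MP}. They decompose observables orthogonally with respect to a general product state. They then compare \emph{two looks} that differ by a swap of coordinates, and bound the weight on a block of coordinates by averaging over a transitive symmetry. We use the same decomposition and the same kind of comparison, with a uniformly random coordinate in place of the symmetry. Each copy of low influence is swapped, with a random sign, into one of a few spare copies. Since actual copies replace actual copies, no Gaussian limit is needed.

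The proof has four steps. We first smooth each local operation, so that it is close to one of low degree. We then attach a private clock, which makes the operation commute with a reference state and restores a trace. Next, the two-look comparison moves all copies of low influence. Finally, the result is rounded to a valid operation. Figure~\ref{fig:flow} shows the dependencies.

Several ingredients are adapted from earlier work. Smoothing followed by a Lindeberg replacement is the scheme of~\cite{MOO,Mossel}, which was carried over to operators in~\cite{QY21,DFN}. Hashing with random signs comes from~\cite{CCF} and here plays the role of the projection in~\cite{GKR}. The clock is a quantum reference frame~\cite{BRS}, used in the spirit of Haagerup's reduction~\cite{HJX}. Our use of Markov's polynomial inequality follows Nisan and Szegedy~\cite{NS}.

This paper makes the following contributions.
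\begin{enumerate}
\item We prove an invariance principle for low-degree observables on copies of an arbitrary multipartite state.
\item We bound the number of copies read by each local operation. The bound is independent of the number of questions and quasipolynomial in the number of answers. The bounds in~\cite{QY21,DFN} are at least exponential in the number of answers, so this is an improvement for depolarized EPR pairs as well.
\item We deduce that constant-size answers give exactly $\NEXP$ and that polynomial-length answers give at most $\mathrm{NEEXP}$.
\item We show that approximate local state transformation is decidable for every noisy source.
\end{enumerate}

Call a state \emph{noisy} if no party shares a perfectly correlated random bit with the other parties (Definition~\ref{def:noisy}). Let $\val_\psi(\mathcal G)$ be the supremum of the winning probability in a one-round game $\mathcal G$ over all strategies that use finitely many copies of $\psi$.

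\begin{theorem}\label{thm:intro}
Let $\psi$ be a noisy finite-dimensional state shared by $p\ge2$ parties. There is a constant $c_\psi$ with the following property. For every $0<\epsilon\le1/2$ and every $p$-player game $\mathcal G$ with at most $t\ge2$ answers per player, some strategy wins with probability at least $\val_\psi(\mathcal G)-\epsilon$ while each of its measurements reads at most
\[
\exp\big((\epsilon^{-1}\log_2t)^{c_\psi}\big)
\]
copies of $\psi$.
\end{theorem}

This is a consequence of Theorem~\ref{thm:main}, which also allows quantum questions and answers. Both are proved in Section~\ref{sec:main}.

Some hypothesis on $\psi$ is necessary, because the conclusion for perfect EPR pairs would contradict~\cite{JNVWY}. An EPR pair affected only by dephasing retains a perfectly correlated bit, and we do not settle that case.

\begin{figure}[t]
\centering
\begin{tikzpicture}[box/.style={draw,rounded corners,align=center,font=\footnotesize,text width=3cm,minimum height=1cm}]
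\node[box] (a) at (0,1.6) {Decay of correlation\\(Lemmas~\ref{lem:mu} and~\ref{lem:decay})};
\node[box] (b) at (4.2,1.6) {Smoothing\\(Lemma~\ref{lem:smooth})};
\node[box] (c) at (8.4,1.6) {Private clock\\(Lemma~\ref{lem:clock})};
\node[box] (d) at (0,0) {Moment bounds\\(Lemmas~\ref{lem:four} and~\ref{lem:holder})};
\node[box] (e) at (4.2,0) {Invariance principle\\(Lemmas~\ref{lem:two} and~\ref{lem:inv})};
\node[box,thick] (f) at (8.4,0) {Main result\\(Theorems~\ref{thm:intro} and~\ref{thm:main})};
\draw[->] (a)--(b); \draw[->] (b)--(f); \draw[->] (c)--(f);
\draw[->] (d)--(e); \draw[->] (e)--(f);
\end{tikzpicture}
\caption{Dependencies among the results used for the main theorem.}
\label{fig:flow}
\end{figure}

\section{Background}

\subsection{Notation}

We write $[n]=\{1,\dots,n\}$. Parties are indexed by $a\in[p]$, and copies of the shared state are called \emph{sites}. The operator norm is $\|\cdot\|$, and UCP means unital and completely positive. For a full-rank state $\sigma$, the Gelfand--Naimark--Segal (GNS) and Kubo--Martin--Schwinger (KMS) inner products are
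\[
\langle F,G\rangle=\Tr(\sigma F^\dagger G),\qquad
\langle F,G\rangle_{\KMS}=\Tr(F^\dagger\sigma^{1/2}G\sigma^{1/2}).
\]
Their norms are denoted by $\|\cdot\|_2$ and $\|\cdot\|_{\KMS}$. Cauchy--Schwarz gives $\|F\|_{\KMS}^2\le\|F\|_2\|F^\dagger\|_2\le\|F\|^2$.

\subsection{Noisy States}

Let $\psi$ be a state on $\cH_1\otimes\dots\otimes\cH_p$ with marginals $\rho_a$. After restricting to their supports, we may assume that $\dim\cH_a\le d$ and $\rho_a\ge\lambda\I$ for some $\lambda>0$.

\begin{defn}\label{def:noisy}
The state $\psi$ is \emph{noisy} if there are no $a\in[p]$ and operators $0\le P\le\I$ on $\cH_a$ and $0\le Q\le\I$ on the other factors such that
\[
0<\Tr\psi(P\otimes Q)=\Tr\psi(P\otimes\I)=\Tr\psi(\I\otimes Q)<1 .
\]
\end{defn}

If such $P$ and $Q$ exist, then $P$ is not a scalar, and $P\otimes\I$ agrees with $\I\otimes Q$ on the support of $\psi$. Hence every full-rank state is noisy. So is an EPR pair after amplitude damping of strength $x\in(0,1)$ on one qubit. Its support is spanned by $\ket{10}$ and $\ket{00}+\sqrt{1-x}\ket{11}$. The first vector forces $P$ and $Q$ to be diagonal with $P_{11}=Q_{00}$, and the second gives $P_{00}=Q_{00}$.

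To quantify the noise, fix $a$ and restrict the joint system of the other parties to the support of its marginal $\rho'$. Define
\[
T(G)=\rho_a^{-1/2}\,\Tr_{\sim a}[\psi(\I\otimes G)]\,\rho_a^{-1/2},
\qquad\text{so that}\qquad
\Tr\psi(F\otimes G)=\langle F^\dagger,T(G)\rangle_{\KMS}.
\]
Here $\Tr_{\sim a}$ traces out the other parties. The map $T$ is unital and sends operators of mean zero to operators of mean zero. Let $\mu_a$ be its norm on those operators, measured in the KMS norms of $\rho'$ and $\rho_a$, and put $\mu=\max_a\mu_a$. For two parties with maximally mixed marginals, this is the maximal correlation used in~\cite{Beigi,QY21}.

\begin{lem}\label{lem:mu}
The state $\psi$ is noisy if and only if $\mu<1$.
\end{lem}

This is a quantum form of a classical fact of Witsenhausen~\cite{Wit}, and related statements appear in~\cite{Beigi,GT}. The Appendix contains a proof.

\subsection{Local Operations and Tests}

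A \emph{local operation} $\Phi$ is a channel from a $t$-dimensional input register and one party's share of the sites to a $t$-dimensional output register. We identify it with the observable
\[
J=\frac1t\sum_{x,y=1}^t\ket x\bra y_{\out}\otimes\Phi^\dagger(\ket x\bra y).
\]
By Choi's theorem, $J$ comes from a channel exactly when $J\ge0$ and $\Tr_{\out}J=\I/t$. We call such a $J$ \emph{valid}. A valid $J$ is the image of a projection under a UCP map, so $J\le\I$. Applying a UCP map to the sites preserves validity. The operation \emph{reads} a site if $J$ acts nontrivially on it.

In a \emph{test}, a referee prepares a state $\varphi$ of the $p$ inputs and a private register $\mathsf R$. The referee then measures the outputs together with $\mathsf R$, using an accepting operator $0\le\Pi\le\I$. With $N$ sites, the acceptance probability is
\begin{equation}\label{eq:val}
\val(J_1,\dots,J_p)=\Tr\big[(V\otimes\psi^{\otimes N})(J_1\otimes\dots\otimes J_p)\big],
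\end{equation}
where $V=t^p\Tr_{\mathsf R}[\varphi\,\Pi^{\mathsf T_{\out}}]$ and $\mathsf T_{\out}$ transposes the outputs. We have
\begin{equation}\label{eq:V}
V\ge0,\qquad \Tr V\le t^{2p}.
\end{equation}
Positivity holds because $V$ has the form $\ket w\bra w$ when $\varphi$ and $\Pi$ have rank one. The trace bound follows from $\Tr_{\out}\Pi\le t^p\I$. We use \eqref{eq:val} to define $\val$ on arbitrary operators.

In an ordinary game, each question selects a local operation. Each tuple of questions determines a test, which supplies fixed inputs and measures the outputs in the standard basis.

\section{Orthogonal Decomposition of Observables}

This section recalls the decomposition of~\cite{MP} in a basis-free form and derives two estimates from it. Fix one party with marginal $\rho$. Its operators act on $N$ sites and on an auxiliary space, which carries a state $\alpha\ge\I/\kappa$. The \emph{reference state} is $\sigma=\alpha\otimes\rho^{\otimes N}$. For a local operation, the auxiliary space consists of the input and output registers, and $\alpha=\I/t^2$.

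Let $E_iF=\Tr_i(\rho_iF)\otimes\I_i$ be the UCP map that averages out site $i$. Put $\partial_i=\mathrm{id}-E_i$ and $E_Z=\prod_{i\in Z}E_i$. The $E_i$ are commuting orthogonal projections for both inner products. Indeed, both inner products factor over the sites, and on one site both give $\langle\I,F\rangle=\Tr\rho F$. Therefore
\[
F=\sum_{S\subseteq[N]}F_S,\qquad F_S=\prod_{i\in S}\partial_i\prod_{i\notin S}E_i\,F,
\]
is an orthogonal decomposition. We write $F^{\le\ell}$ and $F^{>\ell}$ for the sums over $|S|\le\ell$ and $|S|>\ell$. If $F$ has \emph{degree} at most $\ell$, meaning that $F=F^{\le\ell}$, then
\begin{equation}\label{eq:avg}
\sum_i\|\partial_iF\|_2^2=\sum_S|S|\,\|F_S\|_2^2\le\ell\,\|F\|_2^2 .
\end{equation}
We also use that $E_i(AFA')=A\,E_i(F)\,A'$ when $A$ and $A'$ act trivially on site $i$.

The first estimate is a version of Bonami's lemma. Much sharper hypercontractive inequalities are known for depolarizing semigroups~\cite{DGO}, but a crude bound is enough here.

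\begin{lem}\label{lem:four}
If $F$ is Hermitian of degree at most $\ell$, then $(\Tr\sigma F^4)^{1/2}\le\kappa(4/\lambda)^\ell\|F\|_2^2$.
\end{lem}

\begin{proof}
Put $c_S=\|F_S\|$. On the auxiliary space and the sites in $S$, the reference state is at least $\lambda^{|S|}\I/\kappa$. Hence $c_S^2\le\kappa\lambda^{-|S|}\|F_S\|_2^2$.

The term $\Tr(\sigma F_{S_1}F_{S_2}F_{S_3}F_{S_4})$ vanishes if some site lies in exactly one of the four sets. Otherwise, its modulus is at most $c_{S_1}c_{S_2}c_{S_3}c_{S_4}$. Let $\xi_i$ be independent mean-zero variables whose values are the two roots of $x^2=x+1$. Their second, third, and fourth moments are $1$, $1$, and $2$, so
\[
\Tr\sigma F^4\le\E\Big(\sum_Sc_S\prod_{i\in S}\xi_i\Big)^4 .
\]
For real random variables $(u,w)$ independent of $\xi_i$, we have
\[
\E(u+\xi_iw)^4=\E[u^4+6u^2w^2+4uw^3+2w^4]\le\E[u^4+8u^2w^2+4w^4]\le(\|u\|_4^2+4\|w\|_4^2)^2 .
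\]
Induction on the number of sites gives $(\Tr\sigma F^4)^{1/2}\le\sum_S4^{|S|}c_S^2$, and the claim follows.
\end{proof}

The second estimate shows that a test barely sees the high-degree part of an operation. It is the only place in the proof of Theorem~\ref{thm:main} where noise is used.

\begin{lem}\label{lem:decay}
Let $\psi$ be noisy and $L\ge0$. For an operator $F$ on the sites of party $a$ and an operator $G$ on the sites of the other parties,
\begin{equation}\label{eq:decay}
\big|\Tr\psi^{\otimes N}(F^{>L}\otimes G)\big|\le\mu^{L+1}\|F\|_{\KMS}\|G\|_{\KMS}.
\end{equation}
For valid $J_1,\dots,J_p$ and any test, $|\val(J_1,\dots,J_a^{>L},\dots,J_p)|\le t^{2p+4}\mu^L$.
\end{lem}

\begin{proof}
We may compress $G$ to the support of $\rho'^{\otimes N}$. The map $T^{\otimes N}$ sends the component indexed by $S$ to the component indexed by $S$, with norm at most $\mu^{|S|}$. The trace in \eqref{eq:decay} equals $\langle(F^\dagger)^{>L},T^{\otimes N}G^{>L}\rangle_{\KMS}$, so Cauchy--Schwarz proves \eqref{eq:decay}.

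Now expand $J_a$ in the $t^4$ matrix units of its input and output registers. This writes the value as a sum of $t^4$ traces of the form in \eqref{eq:decay}, each with $\|F\|\le1$ and $\|G\|\le\Tr V\le t^{2p}$.
\end{proof}

\section{Smoothing of Local Operations}

In this section, we show that three modifications of a local operation have little effect on any test. In each case the acceptance probability is close to a bounded polynomial of degree about $\log t$, and such a polynomial varies slowly.

We use two classical inequalities~\cite{BE}. Markov's inequality states that a real polynomial $P$ of degree at most $L$ satisfies $\max|P'|\le2L^2\max|P|$ on $[0,1]$. Bernstein's inequality states that a trigonometric polynomial of degree at most $L$ satisfies $\max|P'|\le L\max|P|$.

For $z\in[0,1]$, define the UCP map
\[
\mathsf N_z=\prod_i\big(z\,\mathrm{id}+(1-z)E_i\big),\qquad \mathsf N_zF=\sum_Sz^{|S|}F_S .
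\]
Write $\rho=\sum_{j=1}^{d_a}\lambda_j\ket j\bra j$. For $\theta\in[-\pi,\pi]^{d_a}$, let $U_\theta=(\sum_je^{i\theta_j}\ket j\bra j)^{\otimes N}$. Conjugation by $U_\theta$ fixes $\rho^{\otimes N}$ and commutes with every $E_i$.

\begin{lem}\label{lem:smooth}
Let $\psi$ be noisy, and suppose that $L\ge1$ and $t^{2p+4}\mu^L\le\eta\le1$. Fix a test and valid operators for all parties but one. Let $\nu(J)$ be the value as a function of the remaining operator. For every valid $J$, the following hold.
\begin{enumerate}
\item[(a)] For $\gamma\in[0,1]$, we have $|\nu(\mathsf N_{1-\gamma}J)-\nu(J)|\le2\eta+4L^2\gamma$.
\item[(b)] For disjoint sets of sites $Z_1,\dots,Z_B$, we have $\frac1B\sum_j|\nu(E_{Z_j}J)-\nu(J)|\le2\eta+8L^2/B$.
\item[(c)] For every $\theta$, we have $|\nu(U_\theta^\dagger JU_\theta)-\nu(J)|\le2\eta+2L\sum_j|\theta_j|$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\bar\nu(J)=\nu(J^{\le L})$. By Lemma~\ref{lem:decay}, every valid $J$ satisfies $|\bar\nu(J)-\nu(J)|\le\eta$, and hence $|\bar\nu(J)|\le2$. It suffices to prove the three bounds for $\bar\nu$ without the term $2\eta$.

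The function $z\mapsto\bar\nu(\mathsf N_zJ)$ is a polynomial of degree at most $L$, bounded by $2$ on $[0,1]$. Markov's inequality gives (a). The function $\theta\mapsto\bar\nu(U_\theta^\dagger JU_\theta)$ is a trigonometric polynomial of degree at most $L$ in each coordinate. Bernstein's inequality gives (c).

For (b), take $A\subseteq[B]$ and define
\[
P_A(z)=\bar\nu\Big(\prod_{j\in A}\big((1-z)\,\mathrm{id}+zE_{Z_j}\big)J\Big).
\]
The product is UCP for $z\in[0,1]$. It multiplies $J_S$ by one factor $1-z$ for each $j\in A$ such that $Z_j$ meets $S$. Since the sets are disjoint, $P_A$ has degree at most $L$. Markov's inequality gives
\[
\Big|\sum_{j\in A}\big(\bar\nu(E_{Z_j}J)-\bar\nu(J)\big)\Big|=|P_A'(0)|\le4L^2 .
\]
Apply this to the set of positive terms and to the set of negative terms, and add the two bounds.
\end{proof}

\section{Reduction to Stationary Observables}

Call an operator \emph{stationary} if it commutes with the reference state $\sigma$. The stationary operators form a $*$-algebra, which is preserved by the maps $E_i$ and by swaps of sites. On this algebra, $\tau(Y)=\Tr\sigma Y$ is a faithful tracial state. Thus, the norms $\|Y\|_r=\tau(|Y|^r)^{1/r}$ satisfy H\"older's inequality~\cite{PX}, and $\|\cdot\|_2$ is the GNS norm.

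If $X$ and $Y$ are stationary and Hermitian and $f$ is real and $1$-Lipschitz, then
\begin{equation}\label{eq:lip}
\|f(X)-f(Y)\|_2\le\|X-Y\|_2 .
\end{equation}
To see this, take spectral decompositions $X=\sum x_iP_i$ and $Y=\sum y_jQ_j$. The square of the left side is $\sum_{i,j}(f(x_i)-f(y_j))^2\tau(P_iQ_j)$, and $\tau(P_iQ_j)\ge0$.

A local operation need not be stationary, so we lift it to a larger space. For a positive integer $W$, add a \emph{clock} with basis $\ket u$, where $u\in\{0,\dots,W-1\}^{d_a}$. Its state is
\[
\chi\propto\sum_u\prod_j\lambda_j^{-u_j}\,\ket u\bra u .
\]
The auxiliary state becomes $\alpha=(\I/t^2)\otimes\chi$, and $\alpha\ge\I/\kappa$ for
\begin{equation}\label{eq:kappa}
\kappa=t^2W^d\lambda^{-Wd}.
\end{equation}
Let $\ket{e_\theta}=\sum_ue^{iu\cdot\theta}\ket u$ and $\ket+=W^{-d_a/2}\ket{e_0}$. With $d\theta$ the uniform probability measure, define
\[
\Theta(F)=\int\ket{e_\theta}\bra{e_\theta}\otimes U_\theta^\dagger FU_\theta\,d\theta,
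\qquad \Xi(Y)=\bra+Y\ket+ .
\]

\begin{lem}\label{lem:clock}
The maps $\Theta$ and $\Xi$ are UCP and commute with $\Tr_{\out}$ and with every $E_i$. In addition:
\begin{enumerate}
\item[(a)] $\Theta(F)$ is stationary for every $F$;
\item[(b)] $\|\Theta(F)\|_2\le\|F\|_2$ and $\|\Xi(Y)\|_2\le\sqrt\kappa\,\|Y\|_2$;
\item[(c)] $\Xi\Theta(F)=\E\,U_\theta^\dagger FU_\theta$ for a random $\theta$ with $\E|\theta_j|\le\pi/\sqrt{2W}$ for all $j$.
\end{enumerate}
\end{lem}

\begin{proof}
The first sentence follows from the definitions and $\int\ket{e_\theta}\bra{e_\theta}d\theta=\I$.

For real $y$, put $\phi_j=y\ln\lambda_j$. Then $(\rho^{\otimes N})^{iy}=U_\phi$, and $\chi^{iy}\ket{e_\theta}$ equals $\ket{e_{\theta-\phi}}$ up to a phase. Conjugation by $\sigma^{iy}$ therefore only translates the variable of integration in $\Theta(F)$. This proves (a).

For (b), recall that a UCP map satisfies $\Theta(F)^\dagger\Theta(F)\le\Theta(F^\dagger F)$, and similarly for $\Xi$. The first bound then follows from $\bra{e_\theta}\chi\ket{e_\theta}=1$, and the second from $\ket+\bra+\le\kappa\chi$.

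For (c), the density $|\langle+|e_\theta\rangle|^2$ is the product of the Fej\'er kernels $\sin^2(W\theta_j/2)/(W\sin^2(\theta_j/2))$. Hence $\E\sin^2(\theta_j/2)=1/(2W)$. Now use $|\theta_j|\le\pi|\sin(\theta_j/2)|$.
\end{proof}

\section{Two Looks and the Invariance Principle}

This section shows that sites of low influence can be moved into a small number of spare sites. Here $\psi$ is any state, noisy or not, of any number $q\ge1$ of parties, with marginals $\rho_a\ge\lambda\I$. Party $a$ has an auxiliary state $\alpha_a\ge\I/\kappa$.

\subsection{Smooth Functionals}

Fix an operator $\hat V$ on the auxiliary spaces with $0\le\hat V\le v\bigotimes_a\alpha_a$, and put
\[
\mathcal V(Y_1,\dots,Y_q)=\Tr\big[(\hat V\otimes\psi^{\otimes N})(Y_1\otimes\dots\otimes Y_q)\big].
\]
Fix a real function $f$ such that
\begin{equation}\label{eq:f}
f(x)=\int\hat f(y)e^{ixy}dy,\qquad\int|\hat f(y)|(1+|y|)^3dy\le c .
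\end{equation}
A \emph{tuple} $X=(X_1,\dots,X_q)$ consists of one stationary Hermitian operator per party. Maps such as $E_i$ act on every entry, and $\|X\|_r=\sum_a\|X_a\|_r$. We study the functional
\[
\Psi(X)=\mathcal V\big(f(X_1),\dots,f(X_q)\big).
\]

\begin{lem}\label{lem:holder}
For a tuple $Y$ and exponents $r_a\in[1,\infty]$ with $\sum_a1/r_a\le1$,
\begin{equation}\label{eq:holder}
|\mathcal V(Y)|\le v\prod_a\|Y_a\|_{r_a}.
\end{equation}
For $1\le j\le3$, the $j$-th derivative of $\Psi$ satisfies $|\Psi^{(j)}(X)[G^1,\dots,G^j]|\le vc^q\|G^1\|_4\cdots\|G^j\|_4$.
\end{lem}

\begin{proof}
We have $\pm\bigotimes_aY_a\le\bigotimes_a|Y_a|$. Hence $|\mathcal V(Y)|$ is at most $v$ times the expectation of $\bigotimes_a|Y_a|$ in the state $(\bigotimes_a\alpha_a)\otimes\psi^{\otimes N}$. The $|Y_a|$ commute, and the marginals of this state are the reference states. The classical H\"older inequality gives \eqref{eq:holder}.

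By Duhamel's formula, a $j$-th derivative of $e^{iyX_a}$ is $(iy)^j$ times an average of products of the $j$ directions, interlaced with stationary unitaries. By \eqref{eq:f} and the tracial H\"older inequality, a $j$-th derivative of $f(X_a)$ has $(4/j)$-norm at most $c$ times the product of the $4$-norms of the directions. For $j=0$, this is a bound on the operator norm. These derivatives are Hermitian because $f$ is real.

Finally, expand $\Psi^{(j)}$ by assigning each direction to a party. Applying \eqref{eq:holder} to each term and summing proves the claim.
\end{proof}

\subsection{Moving One Site}

Let $\SW_{i,b}$ denote conjugation by the swap of two distinct sites $i$ and $b$. The next lemma compares two looks at the part of $X$ that depends on site $i$. One look reads site $i$, and the other reads site $b$ instead.

\begin{lem}\label{lem:two}
For a tuple $X$, put $A=E_iX$, $G=\partial_iX$, $\bar G=E_bG$, and $G'=\SW_{i,b}\bar G$. For a uniform sign $s$,
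\[
|\E_s\Psi(A+sG')-\Psi(X)|\le vc^q\Big[\tfrac16\big(\|G\|_4^3+\|\bar G\|_4^3\big)+\tfrac12\|\partial_bG\|_4\big(\|G\|_4+\|\bar G\|_4\big)+\|\partial_bA\|_4\|\bar G\|_4^2\Big].
\]
\end{lem}

\begin{proof}
Expand $\Psi(A+sG')$ and $\Psi(A+G)$ to second order around $A$. Since $\|G'\|_4=\|\bar G\|_4$, Lemma~\ref{lem:holder} bounds the two remainders by the first term in the claim.

Both first-order terms vanish. For $sG'$, this follows by averaging over $s$. For $G$, consider the summand of $\Psi'(A)[G]$ in which party $a$ is differentiated. No other party acts on site $i$, so we may apply $E_i$ to the derivative of $f$ at $A_a$ in the direction $G_a$. Because $A_a$ acts trivially on site $i$, this replaces $G_a$ by $E_iG_a=0$.

For the second-order terms, let $\bar A=E_bA$. The swap preserves $\psi^{\otimes N}$, and therefore $\Psi$, and it fixes $\bar A$. Thus the two looks agree exactly at $\bar A$:
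\[
\Psi''(\bar A)[\bar G,\bar G]=\Psi''(\bar A)[G',G'] .
\]
Replacing $\bar A$ by $A$ changes each side by at most $vc^q\|\partial_bA\|_4\|\bar G\|_4^2$. Also,
\[
\Psi''(A)[G,G]-\Psi''(A)[\bar G,\bar G]=\Psi''(A)[\partial_bG,G+\bar G].
\]
Lemma~\ref{lem:holder} and the factor $1/2$ in Taylor's formula give the other two terms in the claim.
\end{proof}

\subsection{Moving Many Sites}

Let $N=n+D$, and call the last $D$ sites \emph{buckets}. For each $i\in[n]$, independently choose a uniform bucket $h(i)$ and a uniform sign $s_i$. Define
\[
\mathsf h_i=E_i+s_i\,\SW_{i,h(i)}\,E_{h(i)}\,\partial_i .
\]
For $R\subseteq[n]$, let $\mathsf H_R$ apply the maps $\mathsf h_i$, $i\in R$, in increasing order.

The map $\mathsf h_i$ fixes $F_S$ if $i\notin S$ and annihilates it if $i,h(i)\in S$. Otherwise, it moves site $i$ to $h(i)$ and multiplies by $s_i$. Thus $\mathsf H_RF$ acts trivially on $R$. If $F$ has degree at most $\ell$, then $\mathsf H_RF$ has degree at most $\ell$, both in the sites and as a polynomial in the signs. The map $\mathsf H_R$ is unital and preserves Hermiticity and stationarity.

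Since $\E_{s_i}\|\mathsf h_iF\|_2^2=\|E_iF\|_2^2+\|E_{h(i)}\partial_iF\|_2^2\le\|F\|_2^2$, every fixed $h$ satisfies
\begin{equation}\label{eq:contract}
\E_s\|\mathsf H_RF\|_2^2\le\|F\|_2^2 .
\end{equation}

\begin{lem}[Invariance principle]\label{lem:inv}
Let $X$ be a tuple whose entries have degree at most $\ell$ and satisfy $\|X_a\|_2\le1$. Suppose that $\|\partial_iX_a\|_2^2\le\delta$ for all $i\in R$ and all $a$. With $\Gamma=(\kappa(12/\lambda)^\ell)^{1/2}$,
\[
|\E\,\Psi(\mathsf H_RX)-\Psi(X)|\le2vc^qq^3\ell\,\Gamma^3\big(\sqrt\delta+\sqrt{\ell/D}\big).
\]
\end{lem}

\begin{proof}
Consider the step that moves site $i$, and condition on the earlier values of $h$. Let $A$, $G$, and $\bar G$ be as in Lemma~\ref{lem:two} for the current tuple, with $b=h(i)$. For a tuple $Y$ that depends on the earlier signs, write $[Y]_r=\sum_a(\E_s\|Y_a\|_r^r)^{1/r}$, where the expectation is over those signs.

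Bonami's inequality~\cite{OD} states that a real polynomial $P$ of degree at most $\ell$ in uniform signs satisfies $(\E P^4)^{1/2}\le3^\ell\,\E P^2$. By the triangle inequality, the same holds for the norm of a polynomial with values in a Hilbert space. Combining this with Lemma~\ref{lem:four} gives
\[
[Y]_4\le\Gamma[Y]_2\qquad\text{for }Y\in\{G,\bar G,\partial_bG,\partial_bA\}.
\]

Let $g_i=\|\partial_iX\|_2$ for the original tuple. The earlier steps commute with $\partial_i$, so \eqref{eq:contract} gives $[\bar G]_2\le[G]_2\le g_i$ and $[A]_2\le q$. The bucket $b$ is uniform and independent of $A$ and $G$. Averaging \eqref{eq:avg} over the buckets therefore gives
\[
\E_b[\partial_bG]_2\le g_i\sqrt{\ell/D},\qquad\E_b[\partial_bA]_2\le q\sqrt{\ell/D}.
\]
By Lemma~\ref{lem:two} and H\"older's inequality over the signs, this step changes $\E\Psi$ by at most
\[
vc^q\Big[\tfrac13\Gamma^3g_i^3+(\Gamma^2+q\Gamma^3)g_i^2\sqrt{\ell/D}\Big]\le2vc^qq\,\Gamma^3g_i^2\big(\sqrt\delta+\sqrt{\ell/D}\big),
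\]
where we used $g_i\le q\sqrt\delta$ and $\Gamma\ge1$. Finally, $\sum_ig_i^2\le q^2\ell$ by \eqref{eq:avg} and Cauchy--Schwarz.
\end{proof}

\section{Achieving a Bounded Number of Copies}\label{sec:main}

We now combine the preceding results. One difficulty remains: each party must decide which sites to move without knowing the operations chosen by the others. We resolve it by erasing the sites whose influence lies near a common random threshold.

\begin{theorem}\label{thm:main}
Let $\psi$ be a noisy state of $p\ge2$ parties, let $t\ge2$ and $0<\epsilon<1$, and put
\[
\Lambda=\frac{p\,d\log_2(2t/\lambda)}{\epsilon(1-\mu)} .
\]
There is an explicit $k\le\exp(\Lambda^{O(p)})$ with the following property. For every $n$, there is a random seed $\omega$ and, for each party, a map $(J,\omega)\mapsto J^\omega$ from local operations on $n$ sites to local operations that read at most $k$ sites. For all valid $J_1,\dots,J_p$ and every test,
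\[
\E_\omega\big|\val(J_1^\omega,\dots,J_p^\omega)-\val(J_1,\dots,J_p)\big|\le\epsilon .
\]
The constant in $O(p)$ is absolute.
\end{theorem}

\begin{proof}
\emph{Parameters.} Let $\eta=\epsilon/(25p)$, and let $L$ be the least positive integer with $t^{2p+4}\mu^L\le\eta$. Put
\[
\gamma=\frac{\eta}{4L^2},\qquad B=\Big\lceil\frac{8L^2}{\eta}\Big\rceil,\qquad W=\Big\lceil\frac{20L^2d^2}{\eta^2}\Big\rceil .
\]
Define $\kappa$ by \eqref{eq:kappa}, and let
\[
v=\kappa^{2p},\qquad\beta=\eta/v,\qquad\ell=\lceil\gamma^{-1}\ln(1/\beta)\rceil .
\]

Fix a smooth probability density on $[-1,1]$, rescale it to $[-\beta,\beta]$, and convolve it with $\max(0,1-|x-1|)$. The result $f$ is $1$-Lipschitz, takes values in $[0,1]$, and satisfies $|f(x)-x|\le\beta$ on $[0,1]$. Put $f_*(x)=2xf(x)-f(x)^2$. Both functions are supported in $[-1,3]$, and their first five derivatives are $O(\beta^{-5})$. Hence both satisfy \eqref{eq:f} with some $1\le c=O(\beta^{-5})$.

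With $\Gamma$ as in Lemma~\ref{lem:inv}, define $\Delta$, $\delta$, $D$, and $k$ by
\[
\Delta=\frac{\beta^2}{3v}=32v^2c^{2p}p^3\ell\,\Gamma^3\sqrt\delta,\qquad D=\lceil\ell/\delta\rceil,\qquad k=D+\lceil\gamma^{-1}\delta^{-B^p}\rceil .
\]
Each of $L$, $1/\gamma$, $B$, $W$, $\ln\kappa$, $\ln(1/\beta)$, $\ell$, $\ln\Gamma$, and $\ln(1/\delta)$ is at most $\Lambda^{O(1)}$. This gives the stated bound on $k$.

\emph{Construction.} Append $D$ buckets to the $n$ sites. The seed is $\omega=(m,h,s)$, where $m$ is uniform on $\{0,\dots,B^p-1\}$ and independent of $h$ and $s$. We write the integers in this range with $p$ digits in base $B$. Party $a$ transforms $J_a$ as follows.
\begin{enumerate}
\item For $i\in[n]$, let $\Inf_i^a=\|\partial_i\mathsf N_{1-\gamma}J_a\|_2^2$. Say that $i$ has \emph{level} $j\in\{0,\dots,B^p-1\}$ if $\delta^{j+2}<\Inf^a_i\le\delta^{j+1}$. Some sites may have no level.
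\item Let $Z_a$ be the set of sites whose level agrees with $m$ in the first $a$ digits. Put
\[
Y_a=\Theta(E_{Z_a}\mathsf N_{1-\gamma}J_a),\qquad X_a=Y_a^{\le\ell}.
\]
\item Let $R_a=\{i\in[n]:\Inf_i^a\le\delta^{m+1}\}$. Put $X_a'=\mathsf H_{R_a}X_a$ and $K_a=\Xi(f(X_a'))$.
\item Let $M_a=t\Tr_{\out}K_a$ and $C_a=\max(1,M_a)^{-1/2}$, both extended by the identity on the output. Set
\[
J_a^\omega=C_aK_aC_a+t^{-2}(\I-C_aM_aC_a).
\]
\end{enumerate}
We have $0\le K_a\le\I$ and $C_aM_aC_a\le\I$. Hence $J_a^\omega\ge0$, and $\Tr_{\out}J_a^\omega=\I/t$ by direct computation. So $J_a^\omega$ is valid.

Since $\|J_a\|_2\le1$, we have $\sum_i\Inf_i^a\le\max_jj(1-\gamma)^{2j}\le1/\gamma$. Therefore
\begin{equation}\label{eq:heavy}
|[n]\setminus R_a|\le\gamma^{-1}\delta^{-(m+1)} .
\end{equation}
The operation $J_a^\omega$ reads only these sites and the buckets, which is at most $k$ sites in total.

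Each site of $R_a$ either has level $m$, and so lies in $Z_a$, or has $\Inf^a_i\le\delta^{m+2}$. By Lemma~\ref{lem:clock}(b),
\begin{equation}\label{eq:light}
\|\partial_iX_a\|_2^2\le\delta^{m+2}\quad(i\in R_a),\qquad\|X_a\|_2\le1,\qquad\|Y_a-X_a\|_2\le(1-\gamma)^\ell\le\beta .
\end{equation}

Now fix a test, and let $\hat V$ be the tensor product of $V$ with $\ket+\bra+$ on every clock. By \eqref{eq:V} and \eqref{eq:kappa}, we have $\hat V\le t^{2p}\I\le v\bigotimes_a\alpha_a$. With this choice, $\mathcal V(Y)=\val(\Xi Y_1,\dots,\Xi Y_p)$. We bound the error in five steps.

\emph{Step 1: Smoothing.} Apply $\mathsf N_{1-\gamma}$ to one party at a time. By Lemma~\ref{lem:smooth}(a), each application changes the value by at most $3\eta$.

Next apply $E_{Z_a}$ in the order $a=1,\dots,p$. At the $a$-th stage, condition on the first $a-1$ digits of $m$. This fixes the current operators of all other parties, while the $a$-th digit selects $Z_a$ uniformly from $B$ disjoint sets. By Lemma~\ref{lem:smooth}(b), the expected absolute change is at most $3\eta$.

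Finally, apply $\Xi\Theta$ to one party at a time. By Lemmas~\ref{lem:smooth}(c) and~\ref{lem:clock}(c), each change is at most $2\eta+2Ld\pi/\sqrt{2W}\le3\eta$. Altogether,
\begin{equation}\label{eq:e1}
\E|\mathcal V(Y)-\val(J_1,\dots,J_p)|\le9p\eta .
\end{equation}
The remaining steps hold for every fixed $m$.

\emph{Step 2: Truncation.} We have $0\le Y_a\le\I$, so $\|f(Y_a)-Y_a\|\le\beta$. By \eqref{eq:lip} and \eqref{eq:light},
\begin{equation}\label{eq:close}
\|f(X_a)-Y_a\|_2\le2\beta,\qquad\|f(X_a)-X_a\|_2\le3\beta .
\end{equation}
Replacing one party at a time and using \eqref{eq:holder}, with the operator norm for the other parties, gives
\begin{equation}\label{eq:e2}
|\Psi(X)-\mathcal V(Y)|\le2pv\beta=2p\eta .
\end{equation}

\emph{Step 3: Moving a common set.} Let $R=\bigcap_aR_a$ and $X''=\mathsf H_RX$. Lemma~\ref{lem:inv} gives $|\E\Psi(X'')-\Psi(X)|\le\Delta$.

We apply the lemma again with $2p$ parties, the site state $\psi\otimes\psi$, the operator $\hat V\otimes\hat V$, and the tuple $(X,X)$. The constant $v$ becomes $v^2$, and the functional factors over the two groups of parties. This gives $|\E\Psi(X'')^2-\Psi(X)^2|\le\Delta$. Since $|\Psi(X)|\le v$, it follows that $\E(\Psi(X'')-\Psi(X))^2\le\Delta+2v\Delta\le\beta^2$. Thus
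\begin{equation}\label{eq:e3}
\E|\Psi(X'')-\Psi(X)|\le\beta\le p\eta .
\end{equation}

\emph{Step 4: Moving each party's own set.} Let $S=R_a\setminus R$. By \eqref{eq:heavy}, we have $|S|\le p\gamma^{-1}\delta^{-(m+1)}$. Then \eqref{eq:light} gives
\[
\|X_a-E_SX_a\|_2^2\le\sum_{i\in S}\|\partial_iX_a\|_2^2\le p\delta/\gamma .
\]
The maps $\mathsf H_{R_a}$ and $\mathsf H_R$ agree on $E_SX_a$. By \eqref{eq:contract} and $\ell\ge1/\gamma$,
\[
\E\|X_a'-X_a''\|_2^2\le4p\delta/\gamma\le\Delta\le\beta^2 .
\]
Using \eqref{eq:lip} and \eqref{eq:holder} as in Step 2, we obtain
\begin{equation}\label{eq:e4}
\E|\Psi(X')-\Psi(X'')|\le pv\beta=p\eta .
\end{equation}
Note that $\Psi(X')=\val(K_1,\dots,K_p)$.

\emph{Step 5: Normalization.} Apply Lemma~\ref{lem:inv} to party $a$ alone, with $\hat V=\alpha_a$, the function $f_*$, and the set $R_a$. It gives $\E\,\tau(f_*(X_a'))\ge\tau(f_*(X_a))-\beta^2$. Since $(x-f(x))^2=x^2-f_*(x)$, the bounds \eqref{eq:contract} and \eqref{eq:close} imply
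\[
\E\|X_a'-f(X_a')\|_2^2\le\|X_a-f(X_a)\|_2^2+\beta^2\le10\beta^2 .
\]

Every map leading from $J_a$ to $\Xi(X_a')$ is unital and commutes with $\Tr_{\out}$. Hence $t\Tr_{\out}\Xi(X_a')=\I$. The map $F\mapsto t^{-1}\I_{\out}\otimes\Tr_{\out}F$ is an orthogonal projection, so Lemma~\ref{lem:clock}(b) gives
\[
\E\|M_a-\I\|_2\le t^2\sqrt\kappa\;\E\|f(X_a')-X_a'\|_2\le4t^2\sqrt\kappa\,\beta .
\]

Let $\Omega(\cdot)=\Tr[(V\otimes\psi^{\otimes N})\,\cdot\,]$, which is a positive functional. By \eqref{eq:V}, we have $\Omega(\I)\le t^{2p}$, and $\Omega(F^2)\le t^{2p+2}\|F\|_2^2$ for every Hermitian operator $F$ of party $a$. By Cauchy--Schwarz, $|\Omega(OF)|$ and $|\Omega(FO)|$ are at most $t^{2p+1}\|F\|_2$ whenever $\|O\|\le1$. Now write
\[
J_a^\omega-K_a=(C_a-\I)K_aC_a+K_a(C_a-\I)+t^{-2}(\I-C_aM_aC_a).
\]
Both $C_a-\I$ and $\I-C_aM_aC_a$ are functions of $M_a$, and their eigenvalues are bounded in modulus by the corresponding ones of $M_a-\I$. Replacing $K_a$ by $J_a^\omega$ therefore changes the value by at most $3t^{2p+1}\|M_a-\I\|_2$. Since $t^{2p+3}\sqrt\kappa\le\kappa^{p+2}\le v$,
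\begin{equation}\label{eq:e5}
\E|\val(J_1^\omega,\dots,J_p^\omega)-\Psi(X')|\le12pv\beta=12p\eta .
\end{equation}

The sum of \eqref{eq:e1}, \eqref{eq:e2}, \eqref{eq:e3}, \eqref{eq:e4}, and \eqref{eq:e5} is $25p\eta=\epsilon$.
\end{proof}

Each operation is transformed separately, and the law of the seed does not depend on the operations. For this reason, the number of questions plays no role.

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
Choose a strategy whose winning probability is within $\epsilon/2$ of $\val_\psi(\mathcal G)$. Apply Theorem~\ref{thm:main}, with error $\epsilon/2$ and a single seed, to the operation for every question. For each tuple of questions, the expected loss is at most $\epsilon/2$. After averaging over the questions, some fixed seed loses at most $\epsilon/2$. Since $\epsilon^{-1}\log_2t\ge2$, the dependence of $k$ on $p$, $d$, $\lambda$, and $\mu$ can be absorbed into $c_\psi$.
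\end{proof}

\section{Proof Systems and Local State Transformation}

In this section, $\psi$ is a noisy state with algebraic entries. Let $\MIP^*_\psi$ be the class of languages with a one-round proof system of the following kind. The verifier is classical and runs in polynomial time, the $p$ provers share arbitrarily many copies of $\psi$, and the completeness and soundness thresholds are efficiently computable and differ by at least an inverse polynomial. Let $\MIP^*_\psi[\poly,O(1)]$ be the subclass in which the answer length and the two thresholds are constants.

\begin{cor}
The value $\val_\psi(\mathcal G)$ can be computed to any prescribed accuracy. Moreover,
\[
\MIP^*_\psi[\poly,O(1)]=\NEXP,\qquad\MIP^*_\psi\subseteq\mathrm{NEEXP}.
\]
\end{cor}

\begin{proof}
By Theorem~\ref{thm:intro}, it suffices to consider strategies in which each measurement reads at most $k$ copies. Together they read at most $k$ times the number of questions. A search over a finite net of such strategies approximates the value.

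For the upper bounds, a nondeterministic machine guesses the set of copies and a rational measurement for each of the $2^{\poly}$ questions. Entries with $\poly(k,\log t,\log(1/\epsilon))$ bits suffice: mix slightly with the uniform measurement, round, and adjust the last operator. The machine checks positivity and normalization, and evaluates the winning probability by enumerating the verifier's randomness. Each term involves at most $pk$ copies, so the time is $2^{\poly}2^{O(k)}$. Here $k$ is constant for $\MIP^*_\psi[\poly,O(1)]$ and is $2^{\poly}$ for $\MIP^*_\psi$.

For the lower bound, we use the following form of the PCP theorem~\cite{BFL,ALMSS,Raz}. Every language in $\NEXP$ has a classical two-prover one-round proof system with constant-size answers, completeness $1$, and soundness $1/2$. Take its two question sets to be disjoint, and fix a dyadic $0<\zeta\le(1-\mu)/5$. With probability $\zeta$, the new verifier runs this protocol with provers $1$ and $2$. Otherwise, it samples a pair of questions, sends a uniformly chosen member of the pair to both provers, and accepts if their answers agree. Completeness remains $1$.

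Suppose that the two answers to a question $z$ have distributions $P$ and $Q$, and put $w=\frac12\sum_x(P_x^2+Q_x^2)$. Apply \eqref{eq:decay} with $L=0$ to the centered measurement operators. The answers agree with probability at most
\[
\sum_x\Big(P_xQ_x+\mu\sqrt{P_x(1-P_x)Q_x(1-Q_x)}\Big)\le w+\mu(1-w).
\]
Let $e_z$ be the probability of disagreement, so that $1-w\le e_z/(1-\mu)$. On question $z$, each prover then deviates from its most likely answer with probability at most $2e_z/(1-\mu)$.

Let $\bar e$ be the average of $e_z$ in the agreement test. The most likely answers form a classical strategy. On an input outside the language, the original protocol therefore accepts with probability at most $1/2+4\bar e/(1-\mu)$. The new verifier rejects with probability at least
\[
(1-\zeta)\bar e+\zeta\Big(\frac12-\frac{4\bar e}{1-\mu}\Big)\ge\frac\zeta2 .\qedhere
\]
\end{proof}

We next consider local state transformation, with neither communication nor shared randomness. For a target state $\phi$ on $(\mathbb C^t)^{\otimes p}$, let $\mathrm{dist}_n(\phi)$ be the minimum, over local channels $\Phi_a$, of the trace norm of $(\Phi_1\otimes\dots\otimes\Phi_p)(\psi^{\otimes n})-\phi$.

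\begin{cor}
Let $k$ be given by Theorem~\ref{thm:main} with error $\epsilon'=\epsilon/(2t^{3p})$. Every target $\phi$ satisfies
\[
\mathrm{dist}_{pk}(\phi)\le\inf_n\mathrm{dist}_n(\phi)+\epsilon .
\]
In particular, for $\phi$ with algebraic entries, the infimum can be computed to any prescribed accuracy.
\end{cor}

\begin{proof}
Fix local channels on $n$ copies, and let $F^\omega$ be the change in their joint output state under Theorem~\ref{thm:main}. Take a Hermitian basis $O_1,\dots,O_{t^{2p}}$ that is orthonormal for the Hilbert--Schmidt inner product. The tests with accepting operators $(\I+O_j)/2$ give $\E|\Tr O_jF^\omega|\le2\epsilon'$. Each $O_j$ has trace norm at most $t^{p/2}$, so the expected trace norm of $F^\omega$ is at most $\epsilon$. Some fixed seed satisfies this bound, and its $p$ channels read at most $pk$ copies in total. A search over a finite net approximates $\mathrm{dist}_{pk}(\phi)$.
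\end{proof}

\section{Conclusion}

Unlimited copies of a noisy state can be replaced by a bounded number of copies per measurement, for any marginals and any fixed number of parties. The main step is a two-look comparison in a weighted orthogonal decomposition, which moves weakly used copies into a small common pool. A private clock supplies the trace needed to control this comparison.

Two questions remain. The first concerns states, such as dephased EPR pairs, that contain a perfectly shared bit but no perfect entanglement. Lemma~\ref{lem:inv} holds for them, but Lemma~\ref{lem:decay} does not give any decay. The second is whether $\MIP^*_\psi$ with answers of polynomial length is strictly larger than $\NEXP$.

\appendix[Properties of the Maximal Correlation]

\begin{proof}[Proof of Lemma~\ref{lem:mu}]
Suppose that $P$ and $Q$ are as in Definition~\ref{def:noisy}, with common expectation $x$. Their covariance is $x(1-x)$, while the squared KMS norms of $P-x\I$ and $Q-x\I$ are at most $x(1-x)$. Hence $\mu\ge1$.

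For the converse, suppose that $\mu_a\ge1$, and write $\rho=\rho_a$. The KMS adjoint of $T$ is
\[
T^*(F)=\rho'^{-1/2}\Tr_a[\psi(F\otimes\I)]\,\rho'^{-1/2}.
\]
Both $T$ and $T^*$ are unital, and each is a completely positive map composed with a transposition. Thus $\mathcal R=TT^*$ is UCP, say $\mathcal R(X)=\sum_jA_j^\dagger XA_j$. Its eigenvalues have modulus at most $1$. Therefore $\mu_a=1$, and $\mathcal R$ has a non-scalar fixed point.

Let $\mathcal R_*(X)=\sum_jA_jXA_j^\dagger$. Since $\mathcal R$ is self-adjoint for the KMS inner product,
\begin{equation}\label{eq:kms}
\mathcal R_*(\rho^{1/2}Y\rho^{1/2})=\rho^{1/2}\mathcal R(Y)\rho^{1/2}\qquad\text{for all }Y .
\end{equation}
In particular, $\mathcal R_*(\rho)=\rho$. If $X$ is a fixed point of $\mathcal R$, then so is $X^\dagger$, and
\[
\sum_j[X,A_j]^\dagger[X,A_j]=\mathcal R(X^\dagger X)-X^\dagger X .
\]
The right side has expectation zero in $\rho$, so $X$ commutes with every $A_j$. The fixed points therefore form a $*$-algebra $\mathcal F$, the commutant of all the $A_j$ and $A_j^\dagger$.

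For $X\in\mathcal F$, we have $\mathcal R_*(X\rho)=X\rho$. By \eqref{eq:kms}, the algebra $\mathcal F$ is invariant under $X\mapsto\rho^{-1/2}X\rho^{1/2}$. This map is diagonalizable with positive eigenvalues, so it has a non-scalar eigenvector $X\in\mathcal F$. If the eigenvalue is $1$, then $X$ commutes with $\rho$. Otherwise $X$ is nilpotent, and $X^\dagger X$ is non-scalar and commutes with $\rho$.

In both cases, $\mathcal F$ contains a projection $P\notin\{0,\I\}$ that commutes with $\rho$. Let $Q=T^*(P)$, so that $0\le Q\le\I$. Then
\[
\Tr\psi(P\otimes Q)=\langle P,\mathcal R(P)\rangle_{\KMS}=\Tr\rho P=\Tr\rho'Q\in(0,1),
\]
and $\psi$ is not noisy.
\end{proof}

\end{document}
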